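\documentclass[letterpaper,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem*{theorem*}{Theorem}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}{Conjecture}
\newtheorem{question}{Question}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\bone}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\DeclareMathOperator{\meas}{m}
\DeclareMathOperator{\lcm}{lcm}

\title[Moving targets without monotonicity]{Khintchine's theorem with a moving target: polynomial decay in place of monotonicity}
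\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Michaud and Ram\'irez proved that, for any real sequence $(\gamma_q)$ and almost every $\alpha$, the inequality
\[
\|q\alpha-\gamma_q\|<\psi(q)
\]
has infinitely many solutions, provided that $\psi$ is decreasing and $\sum\psi(q)(\log q)^{-1/2-\eps}$ diverges. We remove the extra divergence and replace monotonicity by polynomial decay: it is enough that $\psi(q)=O(q^{-c})$ for some $c>0$ and that $\sum\varphi(q)\psi(q)/q$ diverges. This is the weak Duffin--Schaeffer conjecture with a moving target for all polynomially decaying functions. For these functions we deduce an exact criterion: full measure holds for every moving target if and only if Catlin's series diverges, that is, if and only if it holds for the target fixed at $0$. The monotonic conjecture of Hauke and Ram\'irez follows as a special case.
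\end{abstract}

\maketitle

\section{Introduction}

Let $\psi:\NN\to\RR_{\geq0}$, and let $\gamma=(\gamma_q)_{q\geq1}$ be a real sequence. Writing $\|\cdot\|$ for the distance to the nearest integer, we study the Lebesgue measure $\meas$ of
\[
W(\psi,\gamma)=\{\alpha\in[0,1]:\|q\alpha-\gamma_q\|<\psi(q)\text{ for infinitely many }q\}.
\]
On the circle $\TT=\RR/\ZZ$, the inequality says that at time $q$ the rotation by $\alpha$ hits a target with center $\gamma_q$ and radius $\psi(q)$. The classical result concerns a center that stays put.

\begin{theorem*}[Sz\"usz, \cite{Szusz}]
Let $\gamma$ be constant and $\psi$ decreasing. Then $W(\psi,\gamma)$ is null if $\sum\psi(q)$ converges, and has full measure otherwise.
\end{theorem*}

Hauke and Ram\'irez raised two problems about centers that move \cite[Conjecture~2 and Question~1]{HR}. Here $\varphi$ is Euler's function.

\begin{conjecture}[Khintchine's theorem with a moving target]\label{conj}
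If $\psi$ is decreasing and $\sum\psi(q)=\infty$, then $\meas(W(\psi,\gamma))=1$ for every sequence $\gamma$.
\end{conjecture}

\begin{question}[Weak Duffin--Schaeffer conjecture with a moving target]\label{quest}
Does the divergence of $\sum\varphi(q)\psi(q)/q$ imply that $\meas(W(\psi,\gamma))=1$ for every sequence $\gamma$?
\end{question}

The closest earlier work is by Michaud and Ram\'irez \cite{MR}, who build on a method of Yu \cite{Yu2}. Their Theorem~1 proves Conjecture~\ref{conj} when $\sum\psi(q)$ still diverges after its terms are divided by $\sqrt{\log q}$ and by certain iterated logarithms. They also prove it when $\gamma$ takes finitely many values. For nonmonotonic $\psi$ and moving targets, Yu \cite{Yu1} has sufficient conditions whose weights involve the divisor function.

More is known when the target is fixed. For $\gamma=0$, Vaaler \cite{Vaaler} proved the Duffin--Schaeffer conjecture \cite{DS} for $\psi(q)=O(1/q)$, and Koukoulopoulos and Maynard \cite{KM} proved it in full. For constant $\gamma$, the statement in Question~\ref{quest} is \cite[Conjecture~1.22]{CT}, and a proof is given in the recent preprint \cite{OpenAI}. We use none of these results.

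\subsection{Removing extra divergence and monotonicity}

Our main theorem answers Question~\ref{quest} for every function of polynomial decay.

\begin{theorem}\label{thm:main}
Let $\gamma$ be any real sequence and $\psi:\NN\to\RR_{\geq0}$ any function. If there is a $c>0$ for which
\begin{equation}\label{eq:hyp}
\sum_{q=1}^\infty\frac{\varphi(q)}{q}\min\{\psi(q),q^{-c}\}=\infty,
\end{equation}
then $\meas(W(\psi,\gamma))=1$. In particular, this holds if $\psi(q)=O(q^{-c})$ and $\sum\varphi(q)\psi(q)/q=\infty$.
\end{theorem}

A decreasing function with divergent sum satisfies \eqref{eq:hyp} with $c=1$. This gives the following corollary, which contains both main theorems of \cite{MR}.

\begin{corollary}\label{cor:mono}
Conjecture~\ref{conj} is true. Moreover, for $\psi$ as in that conjecture, every finite partition of $\NN$ has a part $\pi$ such that $\meas(W(\bone_\pi\psi,\gamma))=1$ for every sequence $\gamma$.
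\end{corollary}

\begin{remark*}
The factor $\varphi(q)/q$ cannot be deleted from \eqref{eq:hyp}, by a variant of the example in \cite{DS}. Choose $N_j$ with $\sum_{d\mid N_j}1/d\geq2^j$, and disjoint finite sets $P_j$ of primes $p>N_j$ with $\sum_{p\in P_j}1/(pN_j)\asymp2^{-j}$. Put $\psi(pN_j/d)=1/(dpN_j)$ for $p\in P_j$ and $d\mid N_j$, and $\psi=0$ elsewhere. Then $\psi(q)\leq1/q$ and $\sum\psi(q)=\infty$. But a point of $W(\psi,0)$ satisfies infinitely many of the inequalities $\|pN_j\alpha\|<1/(pN_j)$, so $W(\psi,0)$ is null.
\end{remark*}

\subsection{An exact criterion}

Among functions of polynomial decay, we can say precisely which ones give full measure for all moving targets. The homogeneous target turns out to be the hardest to hit.

\begin{theorem}\label{thm:catlin}
Suppose that $\psi(q)=O(q^{-c})$ for some $c>0$. The following are equivalent.
\begin{enumerate}
\item[(a)] $\meas(W(\psi,\gamma))=1$ for every sequence $\gamma$.
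\item[(b)] $\meas(W(\psi,0))>0$.
\item[(c)] $\displaystyle\sum_{q=1}^\infty\varphi(q)\max_{n\geq1}\frac{\psi(nq)}{nq}=\infty$.
\end{enumerate}
\end{theorem}

The equivalence of (b) and (c) is a case of Catlin's conjecture, which was proved in \cite{KM}. The new assertion is that they imply (a).

\subsection{Other remarks}

If Theorem~\ref{thm:main} failed, a set $F$ of positive measure would miss all but finitely many targets. We cover the denominators by overlapping families, each having a common divisor and a small sum of $\psi$. Parseval's identity for $\bone_F$ bounds from above the measure that these families cover. The main work is a lower bound for the same measure, Corollary~\ref{cor:union}, which we obtain by trimming the approximation sets until they are essentially disjoint.

At small primes, the model for the trimming is Rogers's theorem that a union of residue classes with given moduli has least density when all residues are zero \cite[p.~242]{HalberstamRoth}. Hesseling and Ram\'irez \cite{HeR} extended that theorem to real residues and applied it to inhomogeneous approximation. Those statements concern intervals no longer than the reciprocal of a common denominator, and ours can be far longer. We therefore run a prime-by-prime argument locally, taking the primes in random order to control the errors. At large primes we use a double count in the manner of K\H{o}v\'ari, S\'os and Tur\'an \cite{KST}.

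Polynomial decay is used in Sections~\ref{sec:nt} and~\ref{sec:small}. We make no claim about Question~\ref{quest} for functions that fail \eqref{eq:hyp} for every $c>0$.

\section{Measure theoretic statements}\label{sec:mt}

The following notation is in force through Section~\ref{sec:large}. Fix $0<c<1$ and put
\[
\sigma=c/10,\qquad J=\lceil3/\sigma\rceil,\qquad\eta=c/(30J).
\]
Let $Q$ be an integer, large in terms of $c$, and put
\[
L=\log Q,\qquad y=\exp\sqrt L,\qquad k=\eta\sqrt L,\qquad\text{so that }y^k=Q^\eta.
\]
Logarithms are natural. Implied constants, and the rate of decay of $o(1)$ as $Q\to\infty$, depend only on $c$.

The letter $p$ denotes a prime, and $v_p$ is the $p$-adic valuation. We write $\omega(n)$ for the number of distinct prime factors of $n$, and $\tau(n)$ for the number of its divisors. An integer is \emph{$z$-smooth} if it has no prime factor above $z$, and $n_{\leq z}$ is the largest $z$-smooth divisor of $n$. We use the estimates of Chebyshev and Mertens freely. Recall also that an integer $q\leq Q$ has at most $2L$ prime power divisors, and satisfies $\tau(q)\leq Q^{o(1)}$ and $q/\varphi(q)\ll\log L$.

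Let $A_q=\{\alpha\in\TT:\|q\alpha-\gamma_q\|<\psi(q)\}$. For a finite set $T\subset\NN$, put $T_d=\{q\in T:d\mid q\}$ and
\[
\Psi(T)=\sum_{q\in T}\psi(q),\qquad\Phi(T)=\sum_{q\in T}\frac{\varphi(q)}q\psi(q),\qquad U(T)=\bigcup_{q\in T}A_q.
\]
We fix a set $S\subset\{1,\dots,Q\}$ such that
\begin{equation}\label{eq:block}
Q^{-2}\leq\psi(q)\leq Q^{-c}\quad(q\in S),\qquad\Phi(S)\leq1.
\end{equation}
Then $\Psi(T)\ll\Phi(T)\log L$ for all $T\subset S$, and in particular $\Psi(S)\leq L$. For $q,r\in S$, define
\[
\Delta(q,r)=\frac{\lcm(q,r)}{\gcd(q,r)},\qquad\rho(q,r)=\sqrt{\frac{\psi(q)\psi(r)}{\Delta(q,r)}}.
\]

The first lemma is the standard overlap estimate, in a form that keeps track of translations.

\begin{lemma}\label{lem:overlap}
For $q,r\in S$, put $\ell=\lcm(q,r)$ and
\[
\xi=\ell\Bigl(\frac{\gamma_q}q-\frac{\gamma_r}r\Bigr),\qquad
\eps=\ell\Bigl(\frac{\psi(q)}q+\frac{\psi(r)}r\Bigr),\qquad
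w=2\gcd(q,r)\min\Bigl\{\frac{\psi(q)}q,\frac{\psi(r)}r\Bigr\}.
\]
For every $t\in\RR$,
\begin{equation}\label{eq:shifted}
\meas(A_q\cap(A_r+t))\leq w\,\#\{n\in\ZZ:|\ell t+n-\xi|<\eps\}.
\end{equation}
Furthermore $w\leq2\rho(q,r)$, $w\eps\leq4\psi(q)\psi(r)$ and $\eps\leq2\Delta(q,r)Q^{-c}$. Hence
\begin{equation}\label{eq:overlap}
\meas(A_q\cap A_r)\leq8\psi(q)\psi(r)+2\rho(q,r).
\end{equation}
\end{lemma}

\begin{proof}
The arcs of $A_q$ and $A_r+t$ have centers $(a+\gamma_q)/q$ and $(b+\gamma_r)/r+t$. As $a$ and $b$ run over residues modulo $q$ and $r$, the difference $b/r-a/q$ takes each value $n/\ell\in\TT$ exactly $\gcd(q,r)$ times. The corresponding arcs meet only if $|\ell t+n-\xi|<\eps$ for some representative $n$, and their intersection is no larger than the shorter arc. This proves \eqref{eq:shifted}. The bounds on $w$ and $\eps$ follow from the definitions, and the count in \eqref{eq:shifted} is at most $2\eps+1$.
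\end{proof}

The second lemma takes the place of the divergence Borel--Cantelli lemma and of a zero-one law.

\begin{lemma}\label{lem:fourier}
Let $F\subset\TT$ have positive measure, and let $Q$ be large in terms of $\meas(F)$. If $T\subset S_d$ and $U(T)\cap F=\emptyset$, then
\[
\meas(U(T))\leq\frac4{\meas(F)^2}\sum_{\substack{0<|n|\leq Q^9\\ d\mid n}}|\widehat{\bone_F}(n)|^2.
\]
\end{lemma}

\begin{proof}
Assume that $T$ is nonempty. Write $U=U(T)$, and let $\Sigma$ be the sum on the right. As $U$ is $1/d$-periodic, $\widehat{\bone_U}$ is supported on multiples of $d$. As $U$ is a union of at most $Q^2$ arcs, $|\widehat{\bone_U}(n)|\leq Q^2/(\pi|n|)$ for $n\neq0$, and so $\sum_{|n|>Q^9}|\widehat{\bone_U}(n)|^2\leq Q^{-5}$. Apply Parseval's identity to $\int\bone_F\bone_U=0$ and separate the zero frequency. By Cauchy--Schwarz,
\[
\meas(F)\meas(U)\leq\meas(U)^{1/2}\Sigma^{1/2}+Q^{-5/2}.
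\]
Since $\meas(U)\geq Q^{-2}$, the last term is at most half of the left side.
\end{proof}

\section{Number theoretic statements}\label{sec:nt}

\subsection{Greatest common divisors}

We need a bound for GCD sums of the kind studied in \cite{DH,ABS}, with an extra parameter $z$. The weights in its proof are those familiar from the resonance method \cite{Sound,Hilberdink}. Let $g$ be the multiplicative function with $g(p^v)=1$ for $v\leq3$ and $g(p^v)=p^{v/6}$ for $v\geq4$.

\begin{lemma}\label{lem:gcd}
There is an absolute constant $C>0$ such that, with $\Gamma=\exp(C\sqrt{L/\log L})$,
\[
\sum_{q,r\in T}\rho(q,r)\,z^{\omega(\Delta(q,r))}g(\Delta(q,r))\leq\Gamma^z\,\Psi(T)
\]
for all $T\subset S$ and $z>0$.
\end{lemma}

\begin{proof}
Let $R=\sqrt{L\log L}$. Define multiplicative functions $f_1,f_2$ by
\[
f_1(p)=\frac{\log p}R,\qquad f_2(p)=\frac R{p\log p}\qquad(p>L),
\]
and $f_1(p^v)=f_2(p^v)=p^{-v/2}$ at all other prime powers. Then $f_1(n)f_2(n)=1/n$. Write $q'=q/\gcd(q,r)$ and $r'=r/\gcd(q,r)$. These are coprime and have product $\Delta(q,r)$. By the inequality of arithmetic and geometric means,
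\[
2\rho(q,r)\leq\psi(q)f_1(q')f_2(r')+\psi(r)f_1(r')f_2(q').
\]
For fixed $q$, the pair $(q',r')$ determines $r$. By symmetry, and on bounding the sums over $q'\mid q$ and $r'\leq Q$ by Euler products, our sum is at most
\[
\sum_{q\in T}\psi(q)\exp\Bigl(z\sum_{p^v\mid q}g(p^v)f_1(p^v)+z\sum_{p^v\leq Q}g(p^v)f_2(p^v)\Bigr).
\]
In the two inner sums, the terms with $v\geq2$ contribute $O(\log L)$, and the primes $p\leq L$ contribute $O(\sqrt L/\log L)$. The primes $p>L$ contribute at most $L/R$ to the first sum and $O(R/\log L)$ to the second. All of these are $O(\sqrt{L/\log L})$.
\end{proof}

Note that $\Gamma=y^{o(1)}$. Call a pair $(q,r)$ \emph{typical} if $\omega(\Delta(q,r))\leq k$ and $\Delta(q,r)$ has no divisor $p^v>y^3$ with $v\geq4$. Lemma~\ref{lem:gcd} with $z=e$ and with $z=1$ gives
\begin{equation}\label{eq:atypical}
\sum_{\substack{q,r\in T\\ \text{not typical}}}\rho(q,r)\leq\bigl(\Gamma^ee^{-k}+\Gamma y^{-1/2}\bigr)\Psi(T)\leq y^{-\eta/2}\Psi(T).
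\end{equation}
Let $\mathcal N$ be the set of $y$-smooth integers having no prime power divisor above $y^3$. It is closed under taking divisors and least common multiples. For a typical pair,
\begin{equation}\label{eq:typical}
\Delta(q,r)_{\leq y}\in\mathcal N\qquad\text{and}\qquad\Delta(q,r)_{\leq y}\leq y^{3k}=Q^{3\eta}.
\end{equation}
We will also use that $\Delta(r_1,r_2)$ always divides $\Delta(q,r_1)\Delta(q,r_2)$.

\subsection{Sparse families}

Call $d\in\NN$ \emph{popular} if $\Psi(S_d)\geq Q^{-2\eta}$. Since $\sum_d\Psi(S_d)=\sum_{q\in S}\psi(q)\tau(q)\leq Q^{o(1)}$, there are at most $Q^{3\eta}$ popular numbers. Hence
\[
\mathcal D=\{dm:d\text{ popular},\ 1\leq m\leq Q^{6\eta}\}
\]
has at most $Q^{9\eta}$ elements. For $q\in S$, let $Y(q)$ be the largest prime $p\in(L,Q^\eta]$ with $q_{\leq p}\in\mathcal D$, and let $Y(q)=L$ if there is none. Put $q^*=q/q_{\leq Q^\eta}$.

We call $T\subset S$ \emph{sparse} if $q^*$ is the same for all $q\in T$ and
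\[
\Psi(T)\leq Y(q)^{-2}\qquad\text{for all }q\in T.
\]
Our aim here is to cover $S$ efficiently by sparse sets. A prime $p$ is \emph{light} for $T$ if $\Psi(T_p)\leq p^{-\sigma}\Psi(T)$.

\begin{lemma}\label{lem:light}
Suppose that $q^*$ is constant on the nonempty set $T\subset S$. For $q\in T$, let $\Pi(q)$ be the product of the primes $p\mid q$ that are light for $T$ and satisfy $Y(q)<p\leq Q^\eta$. Then $\Pi(q)\geq Q^\sigma$ for all but at most $Q^{c/2}$ elements $q\in T$.
\end{lemma}

\begin{proof}
Put $q_1=q_{\leq Y(q)}$ if $Y(q)>L$, and $q_1=1$ otherwise, so that $q_1\in\mathcal D\cup\{1\}$. Fix the values of $q_1$ and of $\Pi=\Pi(q)<Q^\sigma$. Every prime factor of $q/(q^*q_1)$ lies in the set $\mathcal H$ of primes that are at most $L$, or divide $\Pi$, or are not light. The first two kinds contribute $O(L^{1-2\sigma})$ to $\sum_{p\in\mathcal H}p^{-2\sigma}$. The primes above $L$ that are not light contribute at most
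\[
L^{-\sigma}\sum_p\frac{\Psi(T_p)}{\Psi(T)}\leq2L^{1-\sigma}.
\]
By Rankin's trick, the number of possibilities for $q/(q^*q_1)$ is at most
\[
Q^{2\sigma}\prod_{p\in\mathcal H}(1-p^{-2\sigma})^{-1}\leq Q^{2\sigma+o(1)}.
\]
Summing over $q_1$ and $\Pi$, we find at most $Q^{9\eta+3\sigma+o(1)}\leq Q^{c/2}$ exceptions.
\end{proof}

\begin{proposition}\label{prop:cover}
There are finitely many sparse sets $T^\nu\subset S$, with integers $d_\nu\geq1$ and weights $\lambda_\nu>0$, such that $d_\nu$ divides every element of $T^\nu$ and
\begin{gather}
\Phi(S)\ll Q^{-\eta}+\sum_\nu\lambda_\nu\Phi(T^\nu),\label{eq:cover1}\\
\sum_{\nu:\,d_\nu\mid n}\lambda_\nu\ll\frac{\log n}L\qquad(1\leq n\leq Q^9).\label{eq:cover2}
\end{gather}
\end{proposition}

\begin{proof}
Partition $S$ into the classes $S(h)=\{q\in S:q^*=h\}$. A class with $\Psi(S(h))\leq Q^{-2\eta}$ is already sparse. We discard such a class if $h=1$, and otherwise include it with divisor $h$ and weight $1$.

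At most $LQ^{2\eta}$ classes remain. Starting from each of them, define recursively
\[
S(h;p_1,\dots,p_i)=\{q\in S(h;p_1,\dots,p_{i-1}):p_i\mid q,\ Y(q)<p_i\},
\]
where $p_i\leq Q^\eta$ ranges over the primes that are light for $S(h;p_1,\dots,p_{i-1})$. We keep only nonempty sets. If $q$ belongs to a set $T$ of depth $i=J$, then
\[
\Psi(T)\leq L(p_1\cdots p_J)^{-\sigma}\leq L\,Y(q)^{-3}\leq Y(q)^{-2},
\]
so $T$ is sparse. Include it with divisor $\lcm(h,p_1,\dots,p_J)$ and weight $\prod_{i=1}^J(\log p_i/L)$.

There are at most $JLQ^{(J+1)\eta}$ sets of depth less than $J$. The elements that are exceptions to Lemma~\ref{lem:light} for at least one of them contribute at most $JLQ^{(J+1)\eta}Q^{c/2}Q^{-c}\leq Q^{-\eta}$ to $\Phi(S)$. Every other element of the remaining classes lies in sets of depth $J$ whose weights add up to at least $\sigma^J$, by $J$ applications of that lemma. This proves \eqref{eq:cover1}.

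An integer $n\leq Q^9$ has at most $9/\eta$ prime factors above $Q^\eta$, counted with multiplicity, so only $O(1)$ values of $h$ divide it. If one of them exceeds $1$, then $\log n\geq\eta L$. This accounts for the classes of weight $1$ in \eqref{eq:cover2}. The sets of depth $J$ contribute $\ll(\sum_{p\mid n}\log p/L)^J\ll(\log n)/L$.
\end{proof}

\section{Overlaps at small primes}\label{sec:small}

In the homogeneous theory one keeps the reduced fractions, which make up a proportion $\varphi(q)/q$ of $A_q$. The next proposition is a substitute for arbitrary centers. It keeps asymptotically the same total measure.

\begin{proposition}\label{prop:small}
For every $T\subset S$ there are Borel sets $A_q'\subset A_q$ $(q\in T)$ with
\[
\sum_{q\in T}\meas(A_q')\geq(2-o(1))\Phi(T),
\]
such that $A_q'\cap A_r'=\emptyset$ whenever $q\neq r$, the pair $(q,r)$ is typical, and $\Delta(q,r)$ is $y$-smooth.
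\end{proposition}

Call a prime \emph{tiny} if it is at most $L^{1/3}$. Let $p_1,\dots,p_N$ be an ordering of the primes up to $y$ in which the tiny primes come last. It will be chosen at the end. For $0\leq i\leq N$, let $q^{(i)}$ be the largest divisor of $q$ coprime to $p_1\cdots p_i$.

Let $q,r\in T$ be distinct, with $q^{(i)}=r^{(i)}=d$ and $\Delta(q,r)\leq Q^{6\eta}$. We say that $x\in A_q$ and $u\in A_r$ are \emph{$i$-linked} if $d(x-u)$ has finite order $B$ in $\TT$, where
\begin{equation}\label{eq:link}
B\in\mathcal N,\qquad\omega(B)\leq2k+1,\qquad\gcd(B,p_1\cdots p_i)=1.
\end{equation}
For other pairs $(q,r)$ there are no $i$-links. A link is \emph{strong} if in addition $(q,r)$ is typical and $\omega(B)\leq k$. Both relations are symmetric, and \eqref{eq:link} implies that $B\leq y^{6k+3}\leq Q^{7\eta}$.

\begin{lemma}\label{lem:link}
Let $q,r\in T$ be distinct.
\begin{enumerate}
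\item[(a)] If $v_{p_i}(q)=v_{p_i}(r)$, then every $i$-link between $A_q$ and $A_r$ is an $(i-1)$-link.
\item[(b)] All links between $A_q$ and $A_r$, for all $i$ and all orderings, have the same value $B=B(q,r)$.
\item[(c)] For a fixed ordering and fixed $i$, the points of $A_q$ that are $i$-linked to a point of $A_r$ form a set of measure at most $2\rho(q,r)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) holds because multiplication by a power of $p_i$ preserves orders coprime to $p_i$.

Suppose that $x$ and $u$ are $i$-linked, and put $t=x-u$. In the notation of Lemma~\ref{lem:overlap},
\[
\|\ell t-\xi\|<\eps\leq2Q^{6\eta-c}.
\]
The integer $\ell/d$ is composed of $p_1,\dots,p_i$, so $\ell t$ has order $B$. Distinct points of order at most $Q^{7\eta}$ are at distance at least $Q^{-14\eta}$, and this exceeds $2\eps$ because $20\eta<c$. Thus $\ell t$ is determined by $(q,r)$, which proves (b).

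Multiplication by $\ell/d$ is injective on the points whose order is coprime to $p_1\cdots p_i$. So $dt$ is determined too, and hence so is the set $A_r+t$. All the points in (c) therefore lie in one set $A_q\cap(A_r+t)$. Since $\eps<1/2$, its measure is at most $w\leq2\rho(q,r)$, by \eqref{eq:shifted}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:small}]
We construct Borel sets $A_q=A_q^0\supset A_q^1\supset\dots\supset A_q^N$ with the following property.
\begin{itemize}
\item[$(*_i)$] Each $A_q^i$ is $1/q^{(i)}$-periodic, and no point of $A_q^i$ is $i$-linked to a point of $A_r^i$, for any $r\neq q$.
\end{itemize}
This holds for $i=0$, as there are no $0$-links. The sets $A_q'=A_q^N$ will have the required disjointness, because by \eqref{eq:typical} a common point would give an $N$-link with $B=1$.

Assume $(*_{i-1})$. Write $p=p_i$ and $H_a=p^{-a}\ZZ/\ZZ$.

\subsubsection*{Step 1: Removing strong links}
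We treat the elements $q\in T$ in increasing order of $a=v_p(q)$. Write $d=q^{(i)}$. The set $A_q^{i-1}$ is a union of cosets of $H_a$. We will choose a $1/d$-periodic set $C_q\subset A_q^{i-1}$ that contains exactly $\varphi(p^a)$ points of each of these cosets, and has no strong $i$-link to any $C_r$ with $v_p(r)<a$.

Fix one coset and an integer $0\leq b<a$. We claim that at most $\varphi(p^b)$ points of the coset are strongly $i$-linked to sets $C_r$ with $v_p(r)=b$. Let $x_1,x_2$ be two such points, possibly equal. Suppose that they are strongly linked to $u_1\in C_{r_1}$ and $u_2\in C_{r_2}$, with orders $B_1$ and $B_2$. Then $r_1^{(i-1)}=r_2^{(i-1)}=dp^b$, and the order of
\[
dp^b(u_1-u_2)=p^bd(u_1-x_1)+dp^b(x_1-x_2)+p^bd(x_2-u_2)
\]
divides $\lcm(B_1,p^{a-b},B_2)$. By \eqref{eq:typical}, we have $p^{a-b}\in\mathcal N$ and $\Delta(r_1,r_2)\leq Q^{6\eta}$. So this order satisfies \eqref{eq:link} with $i-1$ in place of $i$, and $(*_{i-1})$ forces $r_1=r_2=r$, say.

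Now $r(u_1-u_2)$ has order at most $Q^{7\eta}$. It also lies within $2Q^{-c}$ of $0$, since $u_1,u_2\in A_r$. Hence it is $0$. The order of $u_1-u_2$ thus divides $r$, and it is coprime to $p_1\cdots p_{i-1}$, so it divides $dp^b$.

It follows that the point $(u_2-u_1)-(x_2-x_1)$ is annihilated by $dp^a$. It is also annihilated by $dB_1B_2$, and therefore by $d$. Consequently $x_2-x_1\in H_b$ and, since $C_r$ is $1/d$-periodic,
\[
u_1+(x_2-x_1)\in C_r\cap(u_1+H_b).
\]
The set on the right has $\varphi(p^b)$ points. Keeping $x_1,u_1,r_1$ fixed and varying $x_2$ proves the claim.

Each coset therefore has at least $p^a-\sum_{0\leq b<a}\varphi(p^b)=\varphi(p^a)$ admissible points. Among them keep the $\varphi(p^a)$ points $x$ for which the fractional part of $dx$ is smallest. These fractional parts are distinct on a coset, because $p\nmid d$. The rule is invariant under translation by $1/d$, and it defines a Borel set $C_q$ as required.

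\subsubsection*{Step 2: Removing the other links}
Let $A_q^i$ consist of the points of $C_q$ that are not $i$-linked to a point of any $C_r$. Then $(*_i)$ holds.

Suppose that the pair $(q,r)$ causes a deletion in this step. By Lemma~\ref{lem:link}(a) and $(*_{i-1})$, we have $v_p(q)\neq v_p(r)$. So $p_i$ is the last prime factor of $\Delta(q,r)$ in the ordering, and the pair causes deletions for only one value of $i$. By Step~1, the link is not strong. Therefore either $(q,r)$ is not typical, or it is \emph{bad} in the following sense: $B(q,r)$ has more than $k$ prime factors, and they all come after every prime factor of $\Delta(q,r)$.

Put $\kappa=\lceil k/2\rceil$. For a bad pair, $B(q,r)$ has at least $k-L^{1/3}\geq\kappa$ prime factors that are not tiny. Hence $\Delta(q,r)$ has no tiny prime factor. Writing $s(q)=q_{\leq L^{1/3}}$, we conclude that $s(q)=s(r)$ and $s(q)\mid q^{(i)}$.

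\subsubsection*{Step 3: Choosing the ordering}
Consider
\[
M_i=\sum_{q\in T}\frac{\varphi(q^{(i)})}{q^{(i)}}\meas(A_q^i).
\]
We have $M_0=2\Phi(T)$ and $M_N\leq\sum\meas(A_q')$. Since $\meas(C_q)=p^{-a}\varphi(p^a)\meas(A_q^{i-1})$, the difference $M_{i-1}-M_i$ comes entirely from Step~2. By Lemma~\ref{lem:link}(c) and \eqref{eq:atypical},
\begin{equation}\label{eq:loss}
M_N\geq2\Phi(T)-2y^{-\eta/2}\Psi(T)-2\sum_{(q,r)\text{ bad}}\frac{\varphi(s(q))}{s(q)}\rho(q,r).
\end{equation}
The middle term is $o(\Phi(T))$.

Order the primes in $(L^{1/3},y]$ uniformly at random. By Lemma~\ref{lem:link}(b), a pair with $j=\omega(\Delta(q,r))\geq1$ can be bad only if $j$ specified primes all precede $\kappa$ other specified primes. The probability of this is
\[
\binom{\kappa+j}{j}^{-1}=\kappa\int_0^1z^j(1-z)^{\kappa-1}\,dz.
\]
Apply Lemma~\ref{lem:gcd} to each set $\{q\in T:s(q)=s\}$, and subtract the diagonal terms. The expectation of the last sum in \eqref{eq:loss} is then at most
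\[
\kappa\int_0^\infty(\Gamma^z-1)e^{-(\kappa-1)z}\,dz\cdot\sum_{q\in T}\frac{\varphi(s(q))}{s(q)}\psi(q).
\]
The first factor is $o(1)$, because $\log\Gamma=o(\kappa)$. The second is $O(\Phi(T))$, because
\[
\sum_{p\mid q,\ p>L^{1/3}}\frac1p\leq\sum_{L^{1/3}<p\leq L}\frac1p+\frac{\omega(q)}L\ll1.
\]
So some ordering gives $M_N\geq(2-o(1))\Phi(T)$.
\end{proof}

\section{Overlaps at large primes}\label{sec:large}

In a sparse family, the overlaps of the remaining typical pairs can be deleted at negligible cost.

\begin{proposition}\label{prop:large}
Let $T\subset S$ be sparse. There are Borel sets $E_q\subset A_q$ $(q\in T)$ with
\[
\sum_{q\in T}\meas(E_q)\leq y^{-1/3}\Psi(T),
\]
such that $A_q\cap A_r\subset E_q\cup E_r$ whenever $(q,r)$ is typical and $\Delta(q,r)$ is not $y$-smooth.
\end{proposition}

\begin{proof}
In this proof $p$ ranges over the primes in $(y,Q^\eta]$, and $b\geq0$. For $q\in T$ with $p^{b+1}\mid q$, let $\mathcal R(q,p,b)$ be the set of $r\in T$ such that $(q,r)$ is typical, $v_p(r)=b$, and $\Delta(q,r)$ has no prime factor in $(y,p)$. Put
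\[
V(q,p,b)=\bigcup_{r\in\mathcal R(q,p,b)}A_r,\qquad E_q=A_q\cap\bigcup_{p,b:\ p^{b+1}\mid q}V(q,p,b).
\]
Given a pair as in the statement, let $p$ be the least prime factor of $\Delta(q,r)$ above $y$. Then $p\leq Q^\eta$, since $q^*=r^*$. If, say, $v_p(q)>v_p(r)$, then $A_q\cap A_r\subset E_q$. It remains to bound the measures.

\subsubsection*{Step 1: Reduction to pairs}
Let $\mathcal P(p,b)$ be the set of ordered pairs $(r_1,r_2)$, not necessarily distinct, that lie in a common set $\mathcal R(q,p,b)$. Define
\[
G_{p,b}(x)=\sum_{(r_1,r_2)\in\mathcal P(p,b)}\ \sum_{\substack{0\leq j_1,j_2<p\\ j_1\neq j_2}}\bone_{A_{r_1}}\Bigl(x+\frac{j_1}{p^{b+1}}\Bigr)\bone_{A_{r_2}}\Bigl(x+\frac{j_2}{p^{b+1}}\Bigr).
\]
If exactly $m$ of the points $x+j/p^{b+1}$, $0\leq j<p$, lie in $V(q,p,b)$, then $m(m-1)\leq G_{p,b}(x)$, and so $m\leq1+G_{p,b}(x)^{1/2}$. Since $A_q$ is $1/p^{b+1}$-periodic,
\[
\meas(A_q\cap V(q,p,b))\leq\frac1p\int_{A_q}\bigl(1+G_{p,b}^{1/2}\bigr).
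\]
Put $K_{p,b}=\sum_{q\in T,\ p^{b+1}\mid q}\bone_{A_q}$. Summing over $q,p,b$ and using Cauchy--Schwarz, we get
\begin{equation}\label{eq:cs}
\sum_{q\in T}\meas(E_q)\leq\frac{4L}y\Psi(T)+\Bigl(\sum_{p,b}\int_\TT K_{p,b}^2\Bigr)^{1/2}\Bigl(\sum_{p,b}\frac1{p^2}\int_\TT G_{p,b}\Bigr)^{1/2}.
\end{equation}
By \eqref{eq:overlap}, Lemma~\ref{lem:gcd} and the bound $\Psi(T)\leq1$,
\begin{equation}\label{eq:K}
\sum_{p,b}\int_\TT K_{p,b}^2\leq2L\sum_{q,r\in T}\meas(A_q\cap A_r)\ll L\Gamma\Psi(T).
\end{equation}

\subsubsection*{Step 2: Counting fractions}
Let $\ell,\xi,\eps,w$ be the quantities that Lemma~\ref{lem:overlap} attaches to a pair $(r_1,r_2)\in\mathcal P(p,b)$. As $A_{r_2}$ is $1/p^b$-periodic, this pair contributes
\[
\frac1p\sum_{j=1}^{p-1}\meas\Bigl(A_{r_1}\cap\Bigl(A_{r_2}+\frac j{p^{b+1}}\Bigr)\Bigr)
\]
to $p^{-2}\int G_{p,b}$. Since $v_p(\ell)=b$, the numbers $\ell j/p^{b+1}+n$, with $1\leq j<p$ and $n\in\ZZ$, run once through the reduced fractions with denominator $p$. By \eqref{eq:shifted}, the contribution is at most $w/p$ times the number of these fractions in $(\xi-\eps,\xi+\eps)$.

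We now fix the pair and sum over $p$, which determines $b$. Let $P(r_1,r_2)$ be the largest $p$ for which the pair belongs to some $\mathcal P(p,b)$, or $0$ if there is none. Reduced fractions with denominators in $(Z,2Z]$ are at least $1/(4Z^2)$ apart, so at most $1+8Z^2\eps$ of them lie in our interval. Summing over $Z=2^iy<P(r_1,r_2)$, the total contribution of the pair is
\[
\ll w\Bigl(\frac1y+P(r_1,r_2)\eps\Bigr)\ll\frac{\rho(r_1,r_2)}y+P(r_1,r_2)\psi(r_1)\psi(r_2).
\]
By Lemma~\ref{lem:gcd},
\begin{equation}\label{eq:G}
\sum_{p,b}\frac1{p^2}\int_\TT G_{p,b}\ll\frac\Gamma y\Psi(T)+\sum_{r_1,r_2\in T}P(r_1,r_2)\psi(r_1)\psi(r_2).
\end{equation}

\subsubsection*{Step 3: Using sparseness}
Consider a pair with $p=P(r_1,r_2)>0$. If $p\leq Y(r_1)$, then $\Psi(T)\leq p^{-2}$, so $p\Psi(T)\leq1/y$. Such pairs contribute at most $\Psi(T)/y$ to the last sum in \eqref{eq:G}.

If $p>Y(r_1)$, then $(r_1)_{\leq p}\notin\mathcal D$. By the definition of $\mathcal R(q,p,b)$, the integers $r_1$ and $r_2$ have the same valuation at every prime in $(y,p]$. By \eqref{eq:typical}, $\Delta(r_1,r_2)_{\leq y}\leq Q^{6\eta}$. Hence $(r_1)_{\leq p}=dm$, with $d=\gcd(r_1,r_2)_{\leq p}$ and $m\leq Q^{6\eta}$, and so $d$ is not popular. These pairs contribute at most
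\[
Q^\eta\sum_{r_1\in T}\psi(r_1)\sum_{\substack{d\mid r_1\\ d\text{ not popular}}}\Psi(S_d)\leq Q^{-\eta+o(1)}\Psi(T)\leq\frac{\Psi(T)}y.
\]
Thus \eqref{eq:G} is $O(\Gamma\Psi(T)/y)$. With \eqref{eq:cs} and \eqref{eq:K}, this gives $\sum\meas(E_q)\ll L\Gamma y^{-1/2}\Psi(T)$. The proposition follows, since $L\Gamma=y^{o(1)}$.
\end{proof}

\begin{corollary}\label{cor:union}
If $T\subset S$ is sparse, then $\meas(U(T))\geq\Phi(T)$.
\end{corollary}

\begin{proof}
By Propositions~\ref{prop:small} and~\ref{prop:large}, the sets $A_q'\setminus E_q$ and $A_r'\setminus E_r$ are disjoint for every typical pair with $q\neq r$. Subtract the overlaps of the other pairs, using \eqref{eq:overlap} and \eqref{eq:atypical}. This gives
\[
\meas(U(T))\geq(2-o(1))\Phi(T)-\bigl(y^{-1/3}+8\Psi(T)+2y^{-\eta/2}\bigr)\Psi(T).
\]
Since $\Psi(T)\leq L^{-2}$ and $\Psi(T)\ll\Phi(T)\log L$, the right side is $(2-o(1))\Phi(T)$.
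\end{proof}

\section{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Replace $\psi$ by the minimum in \eqref{eq:hyp} and rename the exponent. We may then assume that $\psi(q)\leq q^{-2c}$ with $0<c<1$, and that $\sum\varphi(q)\psi(q)/q=\infty$.

Put $Q_j=2^{2^j}$. Let $S^j$ be a maximal subset of
\[
\{q:Q_{j-1}<q\leq Q_j,\ \psi(q)\geq Q_j^{-2}\}
\]
subject to $\Phi(S^j)\leq1$. Then $S^j$ satisfies \eqref{eq:block} with $Q=Q_j$. For large $j$, either $S^j$ is the whole displayed set or $\Phi(S^j)\geq1/2$. The integers $q\leq Q_j$ with $\psi(q)<Q_j^{-2}$ contribute at most $1/Q_j$ to our series. Therefore
\begin{equation}\label{eq:diverge}
\sum_j\Phi(S^j)=\infty.
\end{equation}

Suppose that $\meas(W(\psi,\gamma))<1$. Then $F=\TT\setminus\bigcup_{q\geq q_0}A_q$ has positive measure for some $q_0$. For large $j$, apply Proposition~\ref{prop:cover} to $S^j$, and then apply Corollary~\ref{cor:union} and Lemma~\ref{lem:fourier} to each $T^\nu$. We obtain
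\[
\Phi(S^j)\ll Q_j^{-\eta}+\sum_\nu\lambda_\nu\meas(U(T^\nu))
\ll Q_j^{-\eta}+\frac1{\meas(F)^2}\sum_{0<|n|\leq Q_j^9}|\widehat{\bone_F}(n)|^2\,\frac{\log|n|}{\log Q_j}.
\]
For fixed $n\neq0$, the ratios $\log|n|/\log Q_j$ with $Q_j^9\geq|n|$ form a geometric series with sum at most $18$. Since $\sum_n|\widehat{\bone_F}(n)|^2\leq1$, it follows that $\sum_j\Phi(S^j)<\infty$. This contradicts \eqref{eq:diverge}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:mono}]
As in \cite{MR}, we pass to the decreasing function $\tilde\psi(q)=\min\{\psi(q),1/q\}$. By Cauchy condensation, $\sum2^j\psi(2^j)$ diverges. Hence so does $\sum\min\{2^j\psi(2^j),1\}$, and therefore so does $\sum\tilde\psi(q)$. Since $\sum_{q\leq x}\varphi(q)/q\gg x$, partial summation gives $\sum\varphi(q)\tilde\psi(q)/q=\infty$. Given a finite partition of $\NN$, this series diverges on some part $\pi$. Now apply Theorem~\ref{thm:main} to $\bone_\pi\psi$ with $c=1$.
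\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:catlin}]
Put $\bar\psi(q)=\max_{n\geq1}\psi(nq)/n$. The maximum is attained, say at $n=n_q$, and $\bar\psi(q)=O(q^{-c})$. The series in (c) is $\sum\varphi(q)\bar\psi(q)/q$.

Clearly (a) implies (b). If $\alpha\in W(\psi,0)$ is irrational, then reducing its approximations to lowest terms gives infinitely many reduced fractions $a/q$ with $|\alpha-a/q|<\bar\psi(q)/q$. So (b) implies (c), by the Borel--Cantelli lemma.

Finally, assume (c) and let $\gamma$ be given. Put $\bar\gamma_q=\gamma_{n_qq}/n_q$. The inequality $\|q\alpha-\bar\gamma_q\|<\bar\psi(q)$ implies that $\|n_qq\alpha-\gamma_{n_qq}\|<\psi(n_qq)$. Hence $W(\psi,\gamma)$ contains $W(\bar\psi,\bar\gamma)$, which has full measure by Theorem~\ref{thm:main}.
\end{proof}

\end{document}
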